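\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\cro}{cr}
\DeclareMathOperator{\tr}{tr}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\hM}{\widehat{M}}

\title[Ultrapowers of $q$-Gaussian factors]{Ultrapowers of $q$-Gaussian factors,\\ crossings, and amplifications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The $q$-Gaussian factor $\Gamma_q(H)$ is generated by $q$-semicircular variables, whose joint moments enumerate matchings by their crossings. We show that, with infinitely many variables, the weight of a crossing can be recovered from any ultrapower of the factor. More precisely, for $q\neq0$, the amplifications $\Gamma_q(\ell^2)^s$ and $\Gamma_p(\ell^2)^t$ have isomorphic ultrapowers only when $p=q$ and $s=t$. This gives a continuum of pairwise non elementarily equivalent II$_1$ factors without property Gamma. It also gives II$_1$ factors with trivial first-order fundamental group, which answers a question of Goldbring and Hart. The same method shows that for $q\neq0$ and $n$ large, $\Gamma_q(\R^n)$ is not elementarily equivalent to a free group factor.
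\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix $-1<q<1$. A \emph{$q$-semicircular system} is a family $X_1,X_2,\dots$ of self-adjoint noncommutative random variables with joint moments
\[
 \tau(X_{i_1}\cdots X_{i_m})=\sum_{\sigma} q^{\cro(\sigma)}\prod_{\{k,\ell\}\in\sigma}\delta_{i_k i_\ell},
\]
where $\sigma$ runs through the matchings of $\{1,\dots,m\}$ and $\cro(\sigma)$ is the number of crossings. For example, $\tau(X_1^4)=2+q$ and $\tau(X_1X_2X_1X_2)=q$. Bożejko and Speicher \cite{BS91} realized these variables on a deformed Fock space. They generate a von Neumann algebra, denoted $\Gamma_q(\R^n)$ or $\Gamma_q(\ell^2)$ according to their number. At $q=0$ it is a free group factor, and as $q\to1$ the moments become those of independent Gaussian variables.

Josuat-Vergès \cite{JV} showed that connected matchings govern the classical cumulants of $X_1$, as they do its free cumulants. He concluded by pointing to the Fock space realization as the place where the passage from free to classical probability should be studied. A basic question about this passage is how much the resulting probability spaces depend on $q$.

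Guionnet and Shlyakhtenko \cite{GS} proved that $\Gamma_q(\R^n)$ is a free group factor when $|q|$ is small in terms of $n$. Caspers \cite{caspers}, following \cite{BCKW}, proved that $\Gamma_q(\ell^2)\not\cong\Gamma_0(\ell^2)$ for $q\ne0$. The closest result to ours is due to Ding and Yang \cite{DY}: the factors $\Gamma_q(\ell^2)$ are pairwise non-isomorphic. The case of finitely many variables and large $q$ is listed as open in \cite{AJW}.

We consider here a much coarser relation than isomorphism. Two II$_1$ factors are \emph{elementarily equivalent}, written $M\equiv Q$, if they have isomorphic ultrapowers with respect to some ultrafilters. Equivalently, they have the same first-order theory \cite{FHS}. Boutonnet, Chifan and Ioana \cite{BCI} found a continuum of inequivalent factors, distinguished by their central sequences. Factors without property Gamma are harder to separate, and the first inequivalent pair was constructed in \cite{CIKE}. Another problem concerns the amplifications $M^t$. Goldbring and Hart \cite{GH} introduced the \emph{first-order fundamental group} $\{t>0 : M^t\equiv M\}$ and asked whether it can be a proper subgroup of $\R_{>0}$ (see also \cite{GP}).

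Our main result, Theorem~\ref{main}, is that for $q\neq0$,
\[
 \Gamma_q(\ell^2)^s\equiv\Gamma_p(\ell^2)^t \quad\Longleftrightarrow\quad p=q \ \text{ and }\ s=t.
\]
So each value of $q$ has its own first-order theory, and $\Gamma_q(\ell^2)$ is not even equivalent to the $2\times2$ matrices over itself. For finitely many variables, Theorem~\ref{finite} states that $\Gamma_q(\R^n)$ is not equivalent, and in particular not isomorphic, to a free group factor when $q\neq0$ and $n\geq n_0(q)$. These results contrast with the recent announcement \cite{openai} that the interpolated free group factors are all isomorphic.

The proof starts from the map $x\mapsto\frac1n\sum_j X_jxX_j$, which is known to be useful for these algebras \cite{sniady,BCKW,caspers}. In Sections~\ref{sec:rel} and~\ref{sec:local} we show that a $q$-semicircular system at distance $d$ from the standard one is, after a unitary conjugation, within $O(d^{5/4})$ of a linear one. In Section~\ref{sec:finite} we combine this gain with Popa's doubling argument for malleable deformations \cite{popa07}. The result is a $q$-semicircular variable written with the letters of a $p$-Fock space. In Sections~\ref{sec:cross} and~\ref{sec:inf} we compute in two ways the weight of a crossing between two copies of this variable.

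\section{Preliminaries}

Let $H$ be a separable real Hilbert space. The $q$-Fock space $\mathcal F$ is spanned over $\mathbb C$ by the tensors $h_1\otimes\dots\otimes h_m$, which we call \emph{words}. Words of different lengths are orthogonal, and
\begin{equation}\label{inner}
 \langle h_1\otimes\dots\otimes h_m,\,k_1\otimes\dots\otimes k_m\rangle=\sum_{\pi\in S_m}q^{\operatorname{inv}(\pi)}\prod_i\langle h_i,k_{\pi(i)}\rangle .
\end{equation}
Let $c(h)$ add the letter $h$ on the left, and let $a(h)=c(h)^*$. Then $a(h)c(k)=qc(k)a(h)+\langle h,k\rangle$. The operators $X(h)=c(h)+a(h)$ generate $\Gamma_q(H)$. The empty word $\Omega$ defines a faithful trace $\tau$, and $\Gamma_q(H)$ is a II$_1$ factor if $\dim H\geq2$ \cite{BKS,ricard}.

We identify $x$ with $x\Omega$, so that polynomials in the $X(h)$ are the linear combinations of words. As an operator, a word is a combination of products $c(\cdot)\cdots c(\cdot)a(\cdot)\cdots a(\cdot)$ using each of its letters once. The trace of a product of words is a sum over the matchings of their letters with no arch inside a single word. The weight of such a matching is $q^{\cro(\sigma)}$ times the inner products along the arches \cite{BKS,EP}.

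A real contraction $T$ acts letter by letter as a unital, trace-preserving, completely positive map $\Gamma(T)$. This map is an automorphism if $T$ is orthogonal, and a conditional expectation if $T$ is a projection \cite{BKS}. In particular, $\Gamma(q)$ multiplies words of length $m$ by $q^m$.

Let $L=(1-|q|)^{-1}$ and $C_q=\prod_{i\geq1}(1-|q|^i)^{-1}$, and let $\mathcal F_i$ be the closed span of the words of length $i$. We use four known facts.
\begin{enumerate}
\item[(F1)] If $(e_j)$ is orthonormal, the row $(c(e_j))_j$ has norm at most $\sqrt L$ \cite{BS91}. By reversing words, the same holds for creation on the right.
\item[(F2)] The concatenation $\mathcal F_i\otimes\mathcal F_j\to\mathcal F_{i+j}$ has norm at most $C_q^{1/2}$ \cite{bozejko,nou}.
\item[(F3)] $\Gamma(q)$ is bounded from $L^2$ to $L^\infty$, hence from $L^1$ to $L^2$, by a constant depending only on $q$ \cite{bozejko}.
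\item[(F4)] Take the letters in an orthonormal basis $(e_i)$. The form \eqref{inner} remains positive semidefinite if an inversion between $e_i$ and $e_j$ gets an arbitrary weight $q_{ij}=q_{ji}\in[-1,1]$ \cite{BS94}.
\end{enumerate}

We now recall some facts on tracial ultrapowers, see \cite{FHS}. An ultrapower of an ultrapower of $M$ is an ultrapower of $M$, and $\equiv$ is an equivalence relation. For a II$_1$ factor $M$, the amplification $M^t$ is $e(M\otimes M_k(\mathbb C))e$, where $e$ is a projection such that $(\tau\otimes\operatorname{Tr})(e)=t$. Amplifications commute with ultrapowers. So $M\equiv Q$ implies $M^t\equiv Q^t$, and $\{t: M^t\equiv M\}$ is a multiplicative group.

An inclusion $A\subset B$ of tracial von Neumann algebras is \emph{existential} if $B$ embeds in an ultrapower of $A$ by a trace-preserving map that extends the diagonal embedding. Equivalently, any finite list of joint moments of contractions of $B$ with elements of $A$ can be approximated by replacing these contractions with contractions of $A$. The first description shows that the property passes to amplifications. The second one, applied in each coordinate, shows that it passes to $A^{\cV}\subset B^{\cV}$.

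\begin{lem}\label{exist}
The following inclusions are existential:
\begin{enumerate}
\item[(a)] $Q\subset Q*L(\mathbb F_\infty)$, for a separable II$_1$ factor $Q$;
\item[(b)] $\Gamma_p(K)\subset\Gamma_p(K\oplus K\oplus K)$, if $\dim K=\infty$, or if $p=0$ and $\dim K\geq2$.
\end{enumerate}
\end{lem}

\begin{proof}
Part (a) is Popa's free independence theorem \cite{popa95}, and it implies (b) for $p=0$. If $\dim K=\infty$, approximate the given elements of $\Gamma_p(K)$ by their expectations on $\Gamma_p(K')$ with $K'$ finite-dimensional. Then apply $\Gamma(O)$, where $O:K\oplus K\oplus K\to K$ is an orthogonal isomorphism that fixes $K'$.
\end{proof}

\section{An approximate relation between the generators}\label{sec:rel}

From now on $q\neq0$ and $M=\Gamma_q(H)$. Let $e_1,\dots,e_n\in H$ be orthonormal, and put
\[
 X_j=X(e_j)=c_j+a_j,\qquad \Phi(x)=\frac1n\sum_{j=1}^nX_jxX_j,\qquad \varepsilon=\frac{7L}{\sqrt n}.
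\]
For an $n$-tuple $Z$, we write $\|Z\|_r=(\frac1n\sum_i\|Z_i\|_r^2)^{1/2}$. Maps are applied to tuples entry by entry.

\begin{lem}\label{rel}
Each of the following operators has norm at most $\varepsilon$:
\[
 \frac1n\sum_jX_j^2-1,\qquad \Phi-\Gamma(q)\ \text{ on }L^2(M),\qquad \frac1n\big(X_jX_i-qX_iX_j\big)_{1\leq i,j\leq n}.
\]
\end{lem}

\begin{proof}
By (F1), the sums $\sum_jc_jT_j$ and $\sum_jT_ja_j$ have norm at most $\sqrt{nL}\max_j\|T_j\|$. The same holds for the right creation and annihilation operators $c'_j$, $a'_j$. The first bound follows from $X_j^2-1=c_j^2+a_j^2+(1+q)c_ja_j$.

Right multiplication by $X_j$ is $c'_j+a'_j$, and $a_jc'_j=c'_ja_j+\Gamma(q)$. So the second bound follows from
\[
 n(\Phi-\Gamma(q))=\sum_j\big(c_jc'_j+c_ja'_j+c'_ja_j+a_ja'_j\big).
\]

In the third operator, the terms $c_ia_j$ cancel:
\[
 X_jX_i-qX_iX_j=c_jc_i-qc_ic_j+(1-q^2)c_ja_i+a_ja_i-qa_ia_j+(1-q)\delta_{ij}.
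\]
Here $i$ indexes the rows. By (F1), the rows of the first three matrices on the right, and the columns of the next two, have norm at most $L$. The total norm is thus at most $5L\sqrt n+2\leq n\varepsilon$.
\end{proof}

Let $\hM$ be any ultrapower of $M$, with $M$ embedded diagonally. Let $G$ and $\Pi$ be the operators on $L^2(\hM)$ that act in each coordinate as $\Gamma(q)$ and as the projection on $\mathcal F_1$, respectively.

\begin{defn}
A vector of $L^2(\hM)$ is \emph{linear} if it is in the range of $\Pi$.
\end{defn}

A linear vector $x$ is an element of $\hM$, with $\|x\|\leq2\sqrt L\|x\|_2$. Two orthonormal self-adjoint linear elements have the same joint moments as $X_1,X_2$. On $L^2(\hM)$, we have $\|\Phi-G\|\leq\varepsilon$, and since $|q^m-q|\geq|q|(1-|q|)$ for $m\neq1$,
\begin{equation}\label{isol}
 \|(G-q)x\|_2\geq|q|(1-|q|)\,\|x-\Pi x\|_2 .
\end{equation}
Expanding the square and using Lemma~\ref{rel}, we also get the spectral gap
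\begin{equation}\label{gap}
 \|[x,X]\|_2^2\geq2(1-|q|-2\varepsilon)\,\|x-\tau(x)\|_2^2 .
\end{equation}
In particular $\Gamma_q(\ell^2)$ does not have property Gamma, a fact that goes back to Śniady \cite{sniady}. Finally, the third bound of Lemma~\ref{rel} and its adjoint give, for any $n$-tuple $A$ in $\hM$,
\begin{equation}\label{swap}
\begin{split}
 \Big\|\Big(\frac1n\sum_j(X_jX_i-qX_iX_j)A_j\Big)_i\Big\|_2&\leq\varepsilon\|A\|_2,\\
 \Big\|\Big(\frac1n\sum_jA_j(X_iX_j-qX_jX_i)\Big)_i\Big\|_2&\leq\varepsilon\|A\|_2 .
\end{split}
\end{equation}

\section{Local rigidity of $q$-semicircular systems}\label{sec:local}

\begin{prop}\label{local}
There are $C_0,d_0>0$, depending only on $q$, with the following property. Suppose $0<d\leq d_0$ and $\varepsilon\leq d^3$. Let $Y$ be a self-adjoint $n$-tuple in $\hM$ with the same joint moments as $X$, such that $\|Y-X\|_2\leq d$. Then there is a unitary $w\in W^*(X,Y)$ such that
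\[
 \|(1-\Pi)(w^*Yw)\|_2\leq C_0\,d^{5/4}.
\]
\end{prop}

\begin{proof}
All implied constants depend only on $q$, and $d\leq1$. The tuples $X$ and $Y$ generate isomorphic algebras, so \eqref{swap} and the first bound of Lemma~\ref{rel} also hold for $Y$. Let $\Psi(x)=\frac1n\sum_jY_jxX_j$. By the Cauchy--Schwarz inequality, $T=\Psi/(1+\varepsilon)$ is a contraction of $\hM$ and a self-adjoint contraction of $L^2(\hM)$.

\smallskip\noindent
\emph{An approximate intertwiner.} Since $\langle\Psi1,1\rangle\geq1-d^2/2$, we have $\langle(1-T)1,1\rangle\leq2d^2$. Put
\[
 m=\lceil d^{-3/2}\rceil,\qquad \xi=\frac1m\sum_{j=0}^{m-1}T^j(1),\qquad Z_i=Y_i\xi-\xi X_i .
\]
Then $\|\xi\|\leq1$ and $\|T\xi-\xi\|\leq2/m$. The spectral theorem and the inequality $(1-x^j)^2\leq2j(1-x)$ on $[-1,1]$ give $\|\xi-1\|_2^2\leq4md^2$. The spectral theorem also gives
\[
 \|Z\|_2^2\leq2(1+\varepsilon)\langle(1-T)\xi,\xi\rangle\leq2(1+\varepsilon)\langle(1-T)1,1\rangle .
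\]
Hence
\begin{equation}\label{xi}
 \|\Psi\xi-\xi\|\lesssim d^{3/2},\qquad\|\xi-1\|_2\lesssim d^{1/4},\qquad\|Z\|_2\lesssim d .
\end{equation}

\smallskip\noindent
\emph{The tuple $Z$ is almost linear.} Apply the first line of \eqref{swap} to $Y$ with $A_j=\xi X_j$, and the second line to $X$ with $A_j=Y_j\xi$. We get
\[
 \Psi(Z_i)=q\big(Y_i\Psi(\xi)-\Psi(\xi)X_i\big)+R_i,\qquad\|R\|_2\lesssim\varepsilon .
\]
This identity shows that $\|R_i\|\lesssim1$, so $\|R\|_4\lesssim\varepsilon^{1/2}$. With \eqref{xi}, we obtain
\begin{equation}\label{eig}
 \|\Psi Z-qZ\|_4\lesssim d^{3/2}.
\end{equation}
Since $\Psi(x)$ is the product of a row and a column, $\Psi(x)^*\Psi(x)\leq(1+\varepsilon)\Phi(x^*x)$. By (F3) and $\|\Phi-G\|\leq\varepsilon$, this gives
\[
 \|\Psi(x)\|_4^2\lesssim\|x\|_2^2+\varepsilon\|x\|^2 .
\]
So $\|\Psi Z\|_4\lesssim d$, and then $\|Z\|_4\lesssim d$ by \eqref{eig}, because $q\neq0$. We also have $\|Y-X\|_4\lesssim d^{1/2}$, so Hölder's inequality gives $\|(\Psi-\Phi)Z\|_2\lesssim d^{3/2}$. Therefore $\|(G-q)Z\|_2\lesssim d^{3/2}$. By \eqref{isol}, the linear tuple $F=\Pi Z$ satisfies
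\[
 \|Z-F\|_2\lesssim d^{3/2},\qquad\|F\|_\infty\lesssim d .
\]
Let $h=\xi^*\xi$. As $\|(\xi^*-1)F\|_2\leq\|\xi-1\|_2\|F\|_\infty$, we arrive at
\begin{equation}\label{conj}
 \|\xi^*Y\xi-hX-F\|_2\lesssim d^{5/4}.
\end{equation}

\smallskip\noindent
\emph{The element $h$ is almost scalar.} Let $S_i=F_i^*-F_i$. Comparing \eqref{conj} with its adjoint gives $\|[h,X]-S\|_2\lesssim d^{5/4}$. Hence
\[
 \|S\|_2^2\lesssim\Big|\Big\langle h,\frac1n\sum_i[S_i,X_i]\Big\rangle\Big|+d^{5/4}\|S\|_2 .
\]
In each coordinate of the ultrapower, $S_i$ is represented by a vector $g_i\in\mathcal F_1$, and $[S_i,X_i]$ by $g_i\otimes e_i-e_i\otimes g_i$. By (F1), the first term on the right is at most $\varepsilon\|S\|_2$. So $\|S\|_2\lesssim d^{5/4}$, and then $\|[h,X]\|_2\lesssim d^{5/4}$.

Let $\gamma=\|\xi\|_2$. If $d_0$ is small enough, then $\gamma\geq1/2$, and \eqref{gap} gives $\|h-\gamma^2\|_2\lesssim d^{5/4}$. Write $\xi=wh^{1/2}$ with $w$ a unitary of the finite algebra $W^*(X,Y)$. Then
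\[
 \|\xi-\gamma w\|_2\leq\gamma^{-1}\|h-\gamma^2\|_2\lesssim d^{5/4},
\]
and \eqref{conj} becomes $\|w^*Yw-X-\gamma^{-2}F\|_2\lesssim d^{5/4}$. The tuple $X+\gamma^{-2}F$ is linear.
\end{proof}

We now fix $d\leq d_0$ such that $2C_0d^{1/4}<1$ and $4d^2<1-|q|$. Let $n_0(q)$ be the least $n$ such that $\varepsilon\leq d^3$. For this $n$, the constant in \eqref{gap} is larger than $d^2$.

\section{The case of finitely many variables, a doubling argument}\label{sec:finite}

Suppose that $\dim H\geq n=n_0(q)$, that $(p,K)$ is as in Lemma~\ref{exist}(b), and that
\begin{equation}\label{hyp}
 M\equiv\Gamma_p(K)^t .
\end{equation}
Let $K_0,K_1,K_2$ be copies of $K$ and $k=\lceil t\rceil$. Denote by $N_0$, $N_1$, $N_2$, $N_{12}$ the tensor products with $M_k(\mathbb C)$ of
\[
 \Gamma_p(K_0),\quad\Gamma_p(K_0\oplus K_1),\quad\Gamma_p(K_0\oplus K_2),\quad\Gamma_p(K_0\oplus K_1\oplus K_2).
\]
Let $\tr=\tau\otimes\operatorname{Tr}$, and let $e\in N_0$ be a projection with $\tr(e)=t$. Each corner $Q_\bullet=eN_\bullet e$ has the normalized trace $\tau=\tr/t$.

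By \eqref{hyp}, we can identify $M^{\cU}=Q_0^{\cV}$ for some ultrafilters $\cU$ and $\cV$. Taking a further ultrapower over $\mathbb N$, we may assume that $\cV$ is countably incomplete. By Lemma~\ref{exist}(b), there is an ultrapower $\hM$ of $M$ such that
\[
 M\ \subset\ \cM:=Q_0^{\cV}\ \subset\ \cB:=Q_1^{\cV}\ \subset\ Q_{12}^{\cV}\ \subset\ \hM,
\]
where the composite inclusion is the diagonal one. We write $\iota$ for the index of $\cV$, and ``most $\iota$'' means a set of indices that belongs to $\cV$. Represent $X$ by uniformly bounded self-adjoint tuples $X^\iota$ in $Q_0$.

We use Popa's malleable deformation \cite{popa07}, in the form considered by Avsec \cite{avsec}. Let $\alpha_s$ be the automorphism of $N_1$ induced by the rotation of angle $s$ of $K_0\oplus K_1$, and let $\beta$ be induced by $1\oplus(-1)$. Then $\beta$ fixes $N_0$, and $\beta\alpha_s=\alpha_{-s}\beta$. Define
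\[
 D_\iota(s)=\inf\big\{\|U^*\alpha_s(X^\iota)U-X^\iota\|_2\ :\ U\in N_1\text{ unitary},\ U^*\alpha_s(e)U=e\big\},
\]
where the norm is that of $L^2(Q_1)$. In a II$_1$ factor, two projections of equal trace that are close in $L^2$ are conjugate by a unitary close to $1$ in $L^2$. So for each $\iota$, we have $D_\iota(s)\to0$ as $s\to0$.

\begin{lem}\label{endtime}
For most $\iota$, we have $D_\iota(\pi/2)\geq d$.
\end{lem}

\begin{proof}
Let $\alpha=\alpha_{\pi/2}$, and make $L^2(N_1)$ an $N_0$-bimodule by $x\cdot\zeta\cdot y=\alpha(x)\zeta y$. First ignore the matrix factor. Let $\zeta$ be a word, and let $x,y$ be words with letters in $K_0$. The letters of $\alpha(x)$ are in $K_1$. So in $\tau(\zeta^*\alpha(x)\zeta y)$, each letter of $\alpha(x)$ or $y$ must be matched with a letter of $\zeta$ or $\zeta^*$. This quantity therefore depends only on the projections of $x$ and $y$ on a finite-dimensional space of polynomials, and it extends to a normal functional on $\Gamma_p(K_0)\mathbin{\bar\otimes}\Gamma_p(K_0)^{\rm op}$.

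It follows that $L^2(N_1)$ embeds in a multiple of the coarse bimodule $L^2(N_0)\otimes L^2(N_0)$. Cutting by $e$, the $Q_0$-bimodule $\alpha(e)L^2(N_1)e$ embeds in $\mathcal C=(L^2(Q_0)\otimes L^2(Q_0))^{\oplus\infty}$.

Suppose that $D_\iota(\pi/2)<d$, as witnessed by $U$. Then $Ue$ gives a vector $\zeta\in\mathcal C$ such that $\langle x\zeta,\zeta\rangle=\langle\zeta x,\zeta\rangle=\tau(x)$ on $Q_0$, and $\|X^\iota\zeta-\zeta X^\iota\|_2<d$. By \cite{shl}, the space $L^2(Q_0*L(\mathbb F_\infty))$ is the full Fock space of the bimodule $\mathcal C$. In this model, left multiplication by $\zeta$ is the sum of a creation and an annihilation operator, each of norm $1$. So $\zeta$ is an element $v_\iota\in Q_0*L(\mathbb F_\infty)$ with
\[
 \|v_\iota\|\leq2,\qquad\tau(v_\iota)=0,\qquad\|v_\iota\|_2=1,\qquad\|[v_\iota,X^\iota]\|_2<d .
\]
If this happens for most $\iota$, Lemma~\ref{exist}(a) places $(v_\iota)$ in an ultrapower of $\cM$, hence of $M$. This contradicts \eqref{gap}.
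\end{proof}

\begin{prop}\label{newlin}
There is $x\in\cB$ such that $\Pi x\notin\cM$.
\end{prop}

\begin{proof}
By Lemma~\ref{endtime}, for most $\iota$ there is an angle $s_\iota$ of the form $2^{-j}\pi$ such that
\begin{equation}\label{jump}
 D_\iota(s_\iota)<d\leq D_\iota(2s_\iota).
\end{equation}
Let $U_\iota$ witness the first inequality, and let $Y^\iota=U_\iota^*\alpha_{s_\iota}(X^\iota)U_\iota$. Proposition~\ref{local} applies to the tuple $Y=(Y^\iota)$ of $\cB$. Represent the resulting $w$ by unitaries $w_\iota\in Q_1$, and replace $U_\iota$ with $U_\iota(w_\iota+1-e)$. Then $\|Y-\Pi Y\|_2<d/2$.

Suppose that $\Pi(\cB)\subset\cM$. Then $\beta$ fixes $\Pi Y$, so $\|Y^\iota-\beta(Y^\iota)\|_2<d$ for most $\iota$. Fix such an index, drop it from the notation, and let $V=\alpha_s(U\beta(U)^*)$. From $\beta\alpha_s=\alpha_{-s}\beta$, we get $V^*\alpha_{2s}(e)V=e$ and
\[
 V^*\alpha_{2s}(X)V-X=\alpha_s\big(\beta(U)(Y-\beta(Y))\beta(U)^*\big).
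\]
So $D_\iota(2s_\iota)<d$, which contradicts \eqref{jump}.
\end{proof}

When $H$ is finite-dimensional, all linear elements belong to $M$, so that \eqref{hyp} is impossible. The interpolated free group factors are amplifications of $\Gamma_0(\R^2)$ or $\Gamma_0(\ell^2)$. We have thus obtained:

\begin{thm}\label{finite}
Let $q\neq0$ and $n_0(q)\leq n<\infty$. Then $\Gamma_q(\R^n)$ is not elementarily equivalent to any interpolated free group factor, nor to any $\Gamma_p(\ell^2)^t$ with $-1<p<1$ and $t>0$.
\end{thm}

\section{The weight of a crossing}\label{sec:cross}

This section does not use \eqref{hyp}, and its $L^2$-norms are relative to $\tr$. For $y\in N_1$, let $y'\in N_2$ be its image under the automorphism of $N_{12}$ that exchanges $K_1$ and $K_2$. Let $y_i$ be the projection of $y$ on the words having exactly $i$ letters in $K_1$.

\begin{lem}\label{angle}
For a self-adjoint polynomial $y\in N_1$ and $m\geq1$, we have
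\[
 |\tr(yy'yy')|\leq|p|^{m^2}\|yy'\|_2^2+2\|y\|^2\sum_{i<m}\|y_i\|_2^2 .
\]
\end{lem}

\begin{proof}
The product $y_iy'_j$ is a combination of words with $i$ letters in $K_1$ and $j$ letters in $K_2$, where all the former precede all the latter. In $y'_jy_i$, they come in the opposite order. In particular,
\[
 \tr(yy'yy')=\sum_{i,j}\langle y_iy'_j,y'_jy_i\rangle .
\]
Modify \eqref{inner} by giving the weight $1$, instead of $p$, to each inversion between a letter of $K_1$ and a letter of $K_2$. This does not change the norms of $y_iy'_j$ and $y'_jy_i$, which are equal. It removes exactly a factor $p^{ij}$ from their inner product. By (F4) and the Cauchy--Schwarz inequality,
\[
 |\langle y_iy'_j,y'_jy_i\rangle|\leq|p|^{ij}\|y_iy'_j\|_2^2 .
\]
The terms with $i,j\geq m$ contribute at most $|p|^{m^2}\|yy'\|_2^2$. For the others, use $\sum_j\|y_iy'_j\|_2^2\leq\|y\|^2\|y_i\|_2^2$ and the symmetric inequality.
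\end{proof}

The next lemma is an analogue of the Loomis--Whitney inequality. It is the step that will detect the trace of $e$.

\begin{lem}\label{triangle}
Let $v_0,v_1,v_2$ be linearly independent vectors in a Euclidean space. Let $A$, $B$, $C$ be the planes spanned by $\{v_0,v_1\}$, $\{v_1,v_2\}$, $\{v_2,v_0\}$. There is a constant $\kappa$, depending only on $p$ and these vectors, such that
\[
 |\tau(xyz)|\leq\kappa\|x\|_2\|y\|_2\|z\|_2
\]
for all polynomials $x\in\Gamma_p(K\otimes A)$, $y\in\Gamma_p(K\otimes B)$, $z\in\Gamma_p(K\otimes C)$.
\end{lem}

\begin{proof}
We abbreviate $\Gamma(1_K\otimes S)$ to $\Gamma(S)$. Let $\Delta(x)=\sum x_{(1)}\otimes x_{(2)}$ be the formal adjoint of concatenation. It splits a word in all ways into two complementary subwords, with a factor $p$ whenever a letter of the second precedes a letter of the first.

We first show that if $S,T$ are self-adjoint contractions of a plane with $\rho=\|ST\|<1$, then
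\begin{equation}\label{coprod}
 \|(\Gamma(S)\otimes\Gamma(T))\Delta\|\leq\frac{C_p}{1-\rho}.
\end{equation}
Sorting the permutations in \eqref{inner} gives, for words $u,v,r,s$,
\[
 \langle u\otimes v,r\otimes s\rangle=\sum_{i,j\geq0}p^{ij}\sum\langle u_{(1)},r_{(1)}\rangle\langle u_{(2)},s_{(1)}\rangle\langle v_{(1)},r_{(2)}\rangle\langle v_{(2)},s_{(2)}\rangle .
\]
The left side is the inner product of the concatenated words. In the inner sum, $u_{(2)}$ and $s_{(1)}$ have length $i$, while $v_{(1)}$ and $r_{(2)}$ have length $j$.

Now apply $\Gamma(S)$ to $u,r$ and $\Gamma(T)$ to $v,s$. These maps commute with splitting, so the two middle pairings acquire operators of norms at most $\rho^i$ and $\rho^j$. Each of the four splittings has one part of fixed length, so it has norm at most $C_p^{1/2}$ by (F2). The term $(i,j)$ thus defines a form on $\mathcal F\otimes\mathcal F$ of norm at most $C_p^2\rho^{i+j}$. Summing over $i,j$ bounds the squared norm of the adjoint of the operator in \eqref{coprod}, which proves \eqref{coprod}.

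Next, sorting the matchings of three words gives
\begin{equation}\label{three}
 \tau(xyz)=\sum\tau(x_{(2)}y_{(1)})\,\tau(y_{(2)}z_{(1)})\,\tau(z_{(2)}x_{(1)}).
\end{equation}
Let $\theta\in(0,\pi/2]$ be the angle between $A$ and $B$. The orthogonal projection from $A$ to $B$ factors as $S_BOT_A$, where $O$ is an isometry. Here $T_A$ and $S_B$ act on $A$ and $B$ respectively, fix $v_1$, and multiply its orthogonal line by $\sqrt{\cos\theta}$. So the first pairing in \eqref{three} is a pairing of norm $1$ between $\Gamma(T_A)x_{(2)}$ and $\Gamma(S_B)y_{(1)}$. We treat the other two pairings in the same way.

Then \eqref{three} is the trace of a product of three Hilbert--Schmidt operators separated by contractions. Their kernels are $(\Gamma(S_A)\otimes\Gamma(T_A))\Delta x$ and its analogues for $y$ and $z$. Since $S_A$ preserves the norm only on $\R v_0$, and $T_A$ only on $\R v_1$, we have $\|S_AT_A\|<1$. The same holds for $B$ and $C$, and we conclude by \eqref{coprod}.
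\end{proof}

\begin{prop}\label{oneletter}
Let $f\in K_1$ be a unit vector, and let $y=y_1$ be a self-adjoint polynomial in $\Gamma_p(K_0\oplus\R f)\otimes M_k(\mathbb C)$. There is a number $u$ with $0\leq u\leq\|yy'\|_2^2$ such that
\[
 |\tr(yy'yy')-pu|\leq|p|^3\big(\|yy'\|_2^2-u\big).
\]
If $k=1$, we also have $u\leq\kappa^2\|y\|_2^4$, where $\kappa$ depends only on $p$.
\end{prop}

\begin{proof}
By induction on the length of words, we can write $y=\sum_\ell x_\ell X(f)z_\ell$ with polynomials $x_\ell,z_\ell\in N_0$.

Let $v_0,v_1,v_2,v_3$ be unit vectors indexed by a $4$-cycle, with inner product $p$ for adjacent indices and $p^2$ for opposite ones. Up to reordering, their Gram matrix is the tensor square of $\left(\begin{smallmatrix}1&p\\p&1\end{smallmatrix}\right)$, so they exist and are linearly independent. For $x\in N_0$, let $x^{[i]}$ be obtained by replacing each letter $h$ with $h\otimes v_i$. Put $\xi^{ij}=\sum_\ell x_\ell^{[i]}z_\ell^{[j]}$ and $\eta=\xi^{01}\xi^{12}$.

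Expand $\tr(yy'y^*y'^*)$ as a sum over matchings. The two letters $f$ form an arch, and so do their two copies in $K_2$. These arches cross once, and they divide the other letters into four cyclically ordered regions. An arch from region $i$ to region $j$ crosses them with total weight $\langle v_i,v_j\rangle$. This proves the first identity below, and the other two are obtained in the same way:
\[
 \tr(yy'yy')=p\,\langle\eta,\xi^{03}\xi^{32}\rangle,\qquad\|yy'\|_2=\|\eta\|_2,\qquad\|y\|_2=\|\xi^{01}\|_2=\|\xi^{12}\|_2 .
\]

The vectors $v_1$ and $v_3$ have the same projection $p(v_0+v_2)/(1+p^2)$ on the plane $C$ spanned by $v_0,v_2$. Their components $w_1,w_3$ orthogonal to $C$ satisfy
\[
 \|w_1\|^2=\|w_3\|^2=\frac{1-p^2}{1+p^2},\qquad\langle w_1,w_3\rangle=-p^2\|w_1\|^2 .
\]
Write $\eta=\sum_j\eta_j$, where $\eta_j$ has $j$ letters in $K\otimes w_1$ and the others in $K\otimes C$. Since $\xi^{03}\xi^{32}$ is obtained from $\eta$ by changing $w_1$ into $w_3$, we have
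\[
 \tr(yy'yy')=p\sum_{j\geq0}(-p^2)^j\|\eta_j\|_2^2 .
\]
The first assertion follows with $u=\|\eta_0\|_2^2$. If $k=1$, then $\eta_0$ is the projection of $\xi^{01}\xi^{12}$ on $\Gamma_p(K\otimes C)$, and Lemma~\ref{triangle} gives $\|\eta_0\|_2\leq\kappa\|y\|_2^2$.
\end{proof}

\section{The case of infinitely many variables, the parameter and the amplification}\label{sec:inf}

We return to the setting of Section~\ref{sec:finite}, now with $H=K=\ell^2$. The integer $n$ in the definition of $\Phi$ can be arbitrarily large, and $q$ is isolated in the spectrum of $G$. So $\Pi$ is a norm limit of polynomials in the operators $\Phi$. Consequently, for any von Neumann algebra $M\subset A\subset\hM$, \emph{the projection $\Pi$ preserves $A$, and commutes with every bounded $M$-bimodular operator on $L^2(A)$.}

\begin{defn}
An element $Z\in\cB$ is \emph{new} if it is linear, self-adjoint, orthogonal to $\cM$, and $\|Z\|_2=1$.
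\end{defn}

Any nonzero linear element of $\cB$ orthogonal to $\cM$ gives a new element, by normalizing its real or imaginary part. With $x$ as in Proposition~\ref{newlin}, this applies to $\Pi x-E_{\cM}\Pi x$. So new elements exist.

If $Z$ is new, then $Z'$ is linear too, because the exchange of $K_1$ and $K_2$ fixes $M$. It is orthogonal to $Z$, because $E_{Q_1}E_{Q_2}=E_{Q_0}$. Hence
\begin{equation}\label{qcross}
 \tau(ZZ'ZZ')=q,\qquad\|ZZ'\|_2=1 .
\end{equation}

Let $J$ be the projection of $L^2(\cB)$ given in each coordinate by $y\mapsto y_1$. It is well defined and $M$-bimodular, since it is the spectral projection of the map induced by $\Gamma(1\oplus\frac12)$ at the isolated point $\frac12$.

\begin{lem}\label{absval}
We have $|p|=|q|$, and $JZ=Z$ for every new element $Z$.
\end{lem}

\begin{proof}
By Kaplansky's theorem, and since $\cV$ is countably incomplete, a new element is represented in $N_1^{\cV}$ by a bounded family of self-adjoint polynomials. Lemma~\ref{angle} with $m=1$ and \eqref{qcross} give $|q|\leq|p|$. In particular $p\neq0$. The same argument then applies to $\Gamma_p(\ell^2)\equiv\Gamma_q(\ell^2)^{1/t}$, and gives $|p|\leq|q|$.

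If $Z\neq JZ$, a multiple of $Z-JZ$ is new. Lemma~\ref{angle} with $m=2$ then gives $|q|\leq p^4$, which is impossible.
\end{proof}

To apply Proposition~\ref{oneletter}, we need a new element that involves a single vector of $K_1$. For a closed subspace $W\subset K_1$, let $Q(W)=e(\Gamma_p(K_0\oplus W)\otimes M_k(\mathbb C))e$.

\begin{lem}\label{line}
There are lines $W_\iota\subset K_1$ such that the ultraproduct $\prod_{\cV}Q(W_\iota)$ contains a new element.
\end{lem}

\begin{proof}
Choose $n$ and a polynomial $\varphi$ such that $\|\varphi(\Phi)-\Pi\|\leq1/4$. Define $\Phi_\iota$ on $Q_1$ using bounded representatives of $X_1,\dots,X_n$ in $Q_0$. Say that $W$ is \emph{$\iota$-good} if there is $y\in Q(W)$ with
\[
 \|y\|\leq2\sqrt L,\qquad\|y\|_2\leq1,\qquad\|\varphi(\Phi_\iota)(y-E_{Q_0}y)\|_2>1/2 .
\]
Then $\prod_{\cV}Q(W_\iota)$ contains a new element if and only if $W_\iota$ is $\iota$-good for most $\iota$. Indeed, a new element $Z$ satisfies $\|\varphi(\Phi)Z\|_2\geq3/4$. Conversely, a family of witnesses gives an element $y$ of this ultraproduct with $\|\Pi(y-E_{\cM}y)\|_2\geq1/4$.

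So $K_1$ is $\iota$-good for most $\iota$. By taking conditional expectations, it then has a finite-dimensional $\iota$-good subspace. Let $W_\iota$ be one of minimal dimension. It is not $\{0\}$.

Suppose that $\dim W_\iota\geq2$ for most $\iota$, and split $W_\iota$ into two nonzero orthogonal subspaces $W^+_\iota$ and $W^-_\iota$. Let $E^\pm$ be the conditional expectations on $\prod_{\cV}Q(W_\iota^\pm)$, and let $Z\in\prod_{\cV}Q(W_\iota)$ be new. Since $Z=JZ$, we have $Z=E^+Z+E^-Z$. One of the two terms is nonzero, hence a multiple of a new element. This contradicts minimality.
\end{proof}

\begin{thm}\label{main}
Let $p,q\in(-1,1)$ with $q\neq0$, and let $s,t>0$. If $\Gamma_q(\ell^2)^s$ and $\Gamma_p(\ell^2)^t$ have isomorphic ultrapowers, with respect to any ultrafilters, then $p=q$ and $s=t$.
\end{thm}

\begin{proof}
After amplifying, we may assume that $s=1$, so that \eqref{hyp} holds. Let $Z$ be the new element from Lemma~\ref{line}. Represent it by a bounded family of self-adjoint polynomials $y^\iota$ with letters in $K_0\oplus W_\iota$. Since $Z=JZ$, we have $\|y^\iota-y^\iota_1\|_2\to0$ along $\cV$.

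For any polynomial $y\in N_1$, the products $y_iy'_j$ are pairwise orthogonal, so that
\[
 \|yy'-y_1y'_1\|_2^2\leq\|(y-y_1)y'\|_2^2+\|y(y'-y'_1)\|_2^2\leq2\|y\|^2\|y-y_1\|_2^2 .
\]
We may therefore compute \eqref{qcross} with the polynomials $y^\iota_1$. Recall that $\tr=t\tau$ on the corners. For $y=y^\iota_1$, the quantities
\[
 \tr(y^2),\qquad\tr\big((yy')^*yy'\big),\qquad\tr(yy'yy')
\]
tend to $t$, $t$ and $qt$ respectively. Let $u_\iota$ be given by Proposition~\ref{oneletter}, and let $\lambda=\lim_{\cV}u_\iota/t\in[0,1]$. Then
\[
 |q/p-\lambda|\leq p^2(1-\lambda).
\]
By Lemma~\ref{absval}, $q/p=\pm1$. The value $-1$ is impossible, so $p=q$, and then $\lambda=1$.

If $t\leq1$, then $k=1$, and the last assertion of Proposition~\ref{oneletter} gives $t\leq\kappa^2t^2$. So the group $\{t: M^t\equiv M\}$ is bounded below by $\min(1,\kappa^{-2})$. A subgroup of $\R_{>0}$ that is bounded away from $0$ is trivial.
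\end{proof}

\begin{cor}
The factors $\Gamma_q(\ell^2)$, $-1<q<1$, do not have property Gamma and are pairwise non elementarily equivalent. For $q\neq0$, the first-order fundamental group of $\Gamma_q(\ell^2)$ is trivial, and so is the fundamental group of each of its ultrapowers.
\end{cor}

\section{Final remarks}

The hypothesis $q\neq0$ is needed for the conclusion $s=t$, since $\Gamma_0(\ell^2)=L(\mathbb F_\infty)$ is isomorphic to all its amplifications \cite{radulescu}. Some lower bound on $n$ is needed in Theorem~\ref{finite}, because of \cite{GS}. Our value of $n_0(q)$ is effective, but we have not tried to optimize it.

We do not compare $\Gamma_q(\R^n)$ with $\Gamma_p(\R^m)$ when $m,n$ are finite and $p,q$ are both nonzero, because Lemma~\ref{exist}(b) is not available in this case. We also leave open whether $\Gamma_q(\R^n)$ embeds in a free group factor for large $n$. Indeed, Proposition~\ref{local} uses the spectrum of $\Phi$ on the whole ambient algebra. An isomorphism of ultrapowers preserves this spectrum, but an embedding need not.

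\end{document}
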